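\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\oM}{\overline M}
\newcommand{\p}{\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\e}{\epsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\TY}{\mathrm{TY}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{ass}{Assumption}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

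\begin{document}
\title[Cusp flow and Tian-Yau metrics]{Convergence of the cusp K\"ahler-Ricci flow to the Tian-Yau metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a smooth ample divisor in a projective manifold $\oM$ of dimension $n\ge2$ with $-K_{\oM}\equiv(1+\beta)D$, $\beta\geq0$. We determine the limiting behaviour of the K\"ahler-Ricci flow $\omega(t)$ of finite volume cusp metrics on $M=\oM\setminus D$, in classes proportional to $D$, with no assumption of symmetry or smallness. For $\beta=0$ we prove that $t^{1/n}\omega(t)$ converges to an explicit multiple of the complete Ricci-flat metric of Tian and Yau (Theorem \ref{T1}). For $\beta>0$ we assume that $D$ is K\"ahler-Einstein and start from any Carlson-Griffiths metric. The flow then becomes singular at a finite time $T$. At curvature scale $(T-t)^{-2}$ it converges to a steady soliton on the cone over $D$, which is Cao's soliton when $M$ is the complement of a hyperplane (Theorem \ref{T2}). In all other cases the asymptotically conical Tian-Yau metric forms at the vertex, and the maximal curvature is asymptotic to $C(T-t)^{-2/n}e^{C'/(T-t)}$ with an explicit $C'$ (Theorem \ref{T3}).
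\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\oM$ be a compact K\"ahler manifold of dimension $n\ge2$, and let $M=\oM\setminus D$ be the complement of a smooth divisor, cut out by a section $S$ of the associated line bundle $\cO_D$. This paper is about the limiting behaviour of solutions to the K\"ahler-Ricci flow
\begin{equation}\label{krf}
\frac{\p\omega}{\p t}=-\Ric(\omega),\qquad \omega(0)=\omega_0
\end{equation}
on $M$ which have a cusp along $D$. The basic initial data are the Carlson-Griffiths metrics
\begin{equation}\label{CG}
\omega_0=\eta-b\,\ddb\log\log^2\|S\|^2_{h_0}.
\end{equation}
Here $\eta$ is any K\"ahler form on $\oM$, $b>0$, and $h_0$ is any Hermitian metric with $\|S\|_{h_0}<1$ for which $\omega_0>0$. Lott and Zhang \cite{LZ} proved that from such data there is a solution, with bounded curvature on compact time intervals, up to the time
$$T=\sup\{t:\ [\eta]+t(c_1(K_{\oM})+c_1(\cO_D))\text{ is a K\"ahler class}\}.$$
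Chau, Li and Shen \cite{CLS} reached the same time from much more general data, including metrics which are smooth across $D$. These theorems say how long the flow lasts. We ask what it converges to.

As in Cao's theorem on compact manifolds \cite{Cao1}, we consider flows whose class moves along a ray. So we assume that $D$ is ample and
\begin{equation}\label{ray}
c_1(K_{\oM})+c_1(\cO_D)=-\beta\,c_1(\cO_D),\qquad[\eta]=a\,c_1(\cO_D).
\end{equation}
This is automatic when $b_2(\oM)=1$. Then $T=\infty$ if $\beta\le0$, and $T=a/\beta$ if $\beta>0$.

For $\beta<0$ it is known that $\omega(t)/t$ converges to the complete K\"ahler-Einstein metric \cite{Chau,LZ}, which is itself a cusp metric. For $\beta\ge0$ the distinguished metrics on $M$ are the complete Ricci-flat metrics $\omega_\TY$ of Tian-Yau \cite{TY1,TY2} and Bando-Kobayashi \cite{BK}. They have infinite volume, while $\omega(t)$ has finite volume for every $t$. We show that the flow nevertheless converges to them after rescaling.

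We work with potentials. For a Hermitian metric $h$ on $\cO_D$ with curvature $\Theta$, put $x=-\log\|S\|_h^2$. Choose a volume form $\Omega$ on $\oM$ with $\Ric(\Omega)=(1+\beta)\Theta$, so that $\mu=e^{(1+\beta)x}\Omega$ is Ricci-flat on $M$. If $\omega_0=\ddb\phi_0$, then \eqref{krf} is equivalent to $\omega(t)=\ddb\phi(t)$ with
\begin{equation}\label{pma}
\dot\phi=\log\MA(\phi),\qquad\phi(0)=\phi_0,\qquad\text{where }\MA(\phi):=\frac{(\ddb\phi)^n}{\mu}.
\end{equation}

We begin with the log Calabi-Yau case. Let $\ell<\infty$ be the point at which the solution of
\begin{equation}\label{ode}
H''(p)=p^{n-1}e^{H(p)},\qquad H(0)=H'(0)=0
\end{equation}
blows up. The normalization of $\omega_\TY$ is fixed in \S\ref{models}.

\begin{thm}\label{T1}
Let $\beta=0$. Let $\phi$ be a smooth solution of \eqref{pma} on $M\times[0,\infty)$ such that $\phi=ax+o(x)$ as $x\to\infty$, locally uniformly in $t$. Then
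$$t^{1/n}\,\omega(t)\longrightarrow(a/\ell)^{1+1/n}\,\omega_\TY\qquad\text{in }C^\infty_{loc}(M)\text{ as }t\to\infty.$$
In particular $\sup_M|\Rm|\ge C^{-1}t^{1/n}$ for large $t$.
\end{thm}

\begin{rem}
The hypothesis holds for the flow from \eqref{CG} and for the flows constructed in \cite[Theorems 1.1--1.3]{CLS}. For example, $\omega_0$ can be any smooth K\"ahler metric on $\overline M$ in the class $c_1(\oM)$.
\end{rem}

Next let $\beta>0$. Then $D$ is Fano, and we assume that it admits a K\"ahler-Einstein metric. The K\"ahler-Ricci flow on $D$ starting from $\eta|_D$, divided by $a-\beta t$, converges to one such metric $\omega_D$. Let $\cC$ be the normal bundle of $D$ minus its zero section. The metric $\omega_D$ determines a Ricci-flat cone metric on $\cC$, a metric $\omega_\TY$ on $M$ asymptotic to this cone, and a steady soliton $\ddb\Phi(x)$ on $\cC$. We write $\iota_X$ for the map which multiplies a normal vector by $e^{-X/2}$ and then sends it into $M$ by a fixed tubular neighbourhood map. Details are in \S\ref{models}. For a constant $x_0$ set
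\begin{equation}\label{scales}
Q(t)=\frac{2(t+b)}{\beta^2(T-t)^2},\qquad X(t)=\frac{2(t+b)}{\beta(T-t)}-\frac{n-1}{\beta}\log Q(t)+x_0 .
\end{equation}

\begin{thm}\label{T2}
Let $\beta>0$, let $D$ be K\"ahler-Einstein, and let $\omega(t)$ be the flow from \eqref{CG}. There is $x_0\in\R$ such that, as $t\to T$,
$$Q(t)\,\iota_{X(t)}^*\,\omega\big(t+\tau/Q(t)\big)\longrightarrow\ddb\Phi(x-\beta\tau)\qquad\text{in }C^\infty_{loc}(\cC\times\R).$$
If $D$ is a hyperplane in $\PP^n$, the same holds on all of $\C^n\times\R$, with $\iota_X$ replaced by the dilation $z\mapsto e^{X/2}z$. In this case the limit is Cao's soliton on $\C^n$, and $(T-t)^2\sup_M|\Rm|$ has a finite positive limit.
\end{thm}

Theorem \ref{T2} describes the region $x\approx X(t)$. At that scale every compact subset of $M$ shrinks to the vertex of the cone. The next theorem describes what forms there.

\begin{thm}\label{T3}
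Under the assumptions of Theorem \ref{T2}, let
$$\lambda(t)=Q(t)^{-1}e^{-\beta X(t)/n}\ \sim\ C\,(T-t)^{2/n}\exp\Big(-\frac{2(T+b)}{n(T-t)}\Big).$$
Then, as $t\to T$, we have $\lambda(t)^{-1}\omega(t)\to\omega_\TY$ in $C^\infty_{loc}(M)$, and
$$\lambda(t)\sup_M|\Rm(\omega(t))|\longrightarrow\sup_M|\Rm(\omega_\TY)|.$$
The last quantity is positive unless $D$ is a hyperplane in $\PP^n$.
\end{thm}

\begin{rem}
The assumption on $D$ is vacuous when $n=2$. For instance, we obtain the limit of the flow of every Carlson-Griffiths metric on the complement of a smooth plane curve. After rescaling, it is Cao's soliton for a line, the quotient of the Eguchi-Hanson space by a free involution for a conic, the Tian-Yau metric for a cubic, and (by \cite{Chau,LZ}) the K\"ahler-Einstein metric in higher degree.
\end{rem}

\begin{rem}
On compact K\"ahler manifolds the scalar curvature is $O((T-t)^{-1})$ at a finite time singularity (see \cite{JS}), and on compact surfaces so is the full curvature \cite{CCHZ,XZ}. In Theorems \ref{T2} and \ref{T3} the scalar curvature is at least of order $(T-t)^{-2}$. Except in the hyperplane case, the full curvature grows faster than every power of $(T-t)^{-1}$.
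\end{rem}

\begin{rem}
We do not treat singular divisors, or classes which violate \eqref{ray}. For $\beta>0$ our proof uses the expansion of \eqref{CG} along $D$, and it does not cover the other initial data of \cite{CLS}.
\end{rem}

We now describe related work. Lott and Zhang \cite{LZ} proved that the singularity in Theorem \ref{T2} is of Type II. To our knowledge, its rate and model were known only for $n=1$. In that case, following a formal analysis by King \cite{King}, the rate $(T-t)^{-2}$ was proved by Daskalopoulos-Hamilton \cite{DH}, and convergence to the cigar by Daskalopoulos-del Pino \cite{DP} and Daskalopoulos-Sesum \cite{DS}. Chau and Tam \cite{CT} obtained Ricci-flat limits of noncompact flows when the initial metric satisfies a Sobolev inequality and has a decaying Ricci potential. These conditions exclude cusps. Appleton \cite{App} found Eguchi-Hanson singularities in $U(2)$-invariant Ricci flows. In elliptic problems, Tian-Yau metrics were obtained as bubbles of conical K\"ahler-Einstein metrics by Biquard-Guenancia \cite{BG1,BG2}, and of Cheng-Yau metrics by Li-Liu-Viaclovsky \cite{LLV}.

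Both cases are proved in two steps. First we find $\phi$ up to a small error at a large scale, using barriers. For $\beta>0$ the barriers cannot be radial. We build them from the K\"ahler-Ricci flow of $D$ by a Legendre transform in which the slope of $\phi$ serves as the time variable on $D$. The relation between that flow and K\"ahler reduction is due to La Nave-Tian \cite{LT}. Second, we show that a solution which is close to the Tian-Yau potential at one large scale is close to it at all smaller scales (Propositions \ref{innerCY} and \ref{innerAC}). For $\beta=0$ this step adapts B{\l}ocki's use of the Alexandrov-Bakelman-Pucci estimate \cite{Bl}. For $\beta>0$ it is a parabolic iteration modelled on that of Chiu-Sz\'ekelyhidi \cite{ChS}.

\section{Preliminaries}

From now on $\beta\ge0$, and $\omega_D\in c_1(\cO_D)|_D$ satisfies $\Ric(\omega_D)=\beta\omega_D$. Being ample, $D$ is connected.

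\begin{defn}
We use the following conventions.
\begin{enumerate}
\item Chern classes are normalized so that $\Theta$ represents $c_1(\cO_D)$. The Laplacian of $\omega$ is $\Delta=\operatorname{tr}_\omega\ddb$. We write $f\asymp g$ for $C^{-1}g\le f\le Cg$.
\item A \emph{subsolution} is a smooth $\psi$ with $\ddb\psi>0$ and $\dot\psi\le\log\MA(\psi)$. It is a \emph{solution} if equality holds. A \emph{supersolution} is a smooth $\psi$ with $\dot\psi\ge\log\MA(\psi)$ at the points where $\ddb\psi>0$.
\item We fix a linear extension operator $C^\infty(D)\to C^\infty(\oM)$ which is bounded in every $C^k$ and preserves constants.
\end{enumerate}
\end{defn}

A subsolution cannot first touch a supersolution from below at an interior point if one of the two inequalities is strict. If $\phi$ is a solution, $\lambda>0$ and $u$ is pluriharmonic, then
\begin{equation}\label{rescale}
\psi(\cdot,\tau)=\lambda^{-1}\phi(\cdot,t+\lambda\tau)-n\tau\log\lambda+u
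\end{equation}
is a solution in the time variable $\tau$.

\subsection{Radial functions}
We recall a standard extension lemma.

\begin{lem}\label{ext}
Let $\Theta_0$ be a K\"ahler form on $\oM$. Every $f\in C^\infty(D)$ with $\Theta_0|_D+\ddb f>0$ has a smooth extension with $\Theta_0+\ddb f>0$ on $\oM$.
\end{lem}
\begin{proof}
Take any extension. For large $K$, the function $f+K\|S\|^2$ is strictly $\Theta_0$-plurisubharmonic near $D$. Take its regularized maximum with $\e\log\|S\|^2+C$, where $\e$ is small and $C$ is large.
\end{proof}

So we may choose $h$ with $\Theta>0$, $\Theta|_D=\omega_D$ and $x\ge1$. Then
\begin{equation}\label{radial}
\begin{gathered}
\MA(f(x))=e^{-\beta x}\big(A\,f'^{\,n-1}f''+B\,f'^{\,n}\big),\\
A=\frac{ne^{-x}\,i\p x\wedge\bar\p x\wedge\Theta^{n-1}}{\Omega},\qquad B=\frac{e^{-x}\Theta^n}{\Omega}.
\end{gathered}
\end{equation}
The functions $A\ge0$ and $B\asymp e^{-x}$ are smooth on $\oM$, and $A>0$ on $D$. By adjunction $\ddb\log(A|_D)=\beta\omega_D-\Ric(\omega_D)=0$. We scale $\Omega$ so that $A=1$ on $D$. Note that the distance to $D$ in $\oM$ is $\asymp e^{-x/2}$.

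\subsection{The model metrics}\label{models}
Put
$$\varrho=\frac{(nx)^{1+1/n}}{n+1}\quad\text{if }\beta=0,\qquad\varrho=(n/\beta)^{1+1/n}e^{\beta x/n}\quad\text{if }\beta>0 .$$
We use the following existence theorem. For $\beta=0$ see \cite{TY1}, with the decay proved in \cite{Hein} (see also \cite[\S3]{HSVZ}). For $\beta>0$ see \cite{BK,TY2} and \cite[\S2]{CH}.

\begin{thm}\label{TY}
There is a smooth strictly plurisubharmonic function $\phi_\TY$ on $M$ with $\MA(\phi_\TY)=1$ such that, for some $\nu>0$ and all $k\ge0$, in the metric $\ddb\varrho$,
$$|\nabla^k(\phi_\TY-\varrho)|\le
\begin{cases}C_k\,e^{-\nu\sqrt x}&\text{if }\beta=0,\\ C_k\,\varrho^{1-\nu-k/2}&\text{if }\beta>0.\end{cases}$$
\end{thm}

We set $\omega_\TY=\ddb\phi_\TY$. For $\beta=0$ its volume growth has the non-integer order $2n/(n+1)$, so it is not flat.

Let $\beta>0$. On $\cC\subset\cO_D|_D$ we also write $x=-\log|\cdot|_h^2$. Then $\ddb\varrho$ is a Ricci-flat cone metric with vertex at $x=-\infty$, and $\varrho$ is a multiple of the squared radius. Near $D$ take holomorphic coordinates $(z_1,z')$ with $D=\{z_1=0\}$. In the coordinates $(e^{X/2}z_1,z')$ on the target, $\iota_X$ tends to the identity in $C^\infty_{loc}$ as $X\to\infty$. Hence the pullbacks of the complex structure, of $x-X$ and of $e^{-\beta X}\mu$ converge to the complex structure of $\cC$, to $x$ and to $(\ddb\varrho)^n$.

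For the steady soliton of \cite{Cao2}, put $m=(n-1)/\beta$ and define $G$ and $\Lambda$ on $(0,\infty)$ by
$$G'(y)=\frac1\beta\log\Big(\beta\int_0^y\xi^{n-1}e^{\beta\xi}d\xi\Big),\qquad G(y)=\frac{y^2}2+m(y\log y-y)+\Lambda(y).$$
Direct computation gives
\begin{equation}\label{G}
\log G''+\beta\Lambda'=0,\qquad G''\ge\max\Big(1,\frac n{\beta y}\Big),\qquad G''\asymp1+\frac1y .
\end{equation}
The function $\Lambda'-\beta^{-1}\log y$ is smooth at $y=0$. For a suitable constant of integration we have
\begin{equation}\label{Lambda}
\Lambda(y)=-\frac m\beta\log y+O(1/y)\qquad(y\to\infty),
\end{equation}
and this expansion may be differentiated. Let $\Phi(x)=\sup_{y>0}(xy-G(y))$. Then $\Phi'^{\,n-1}\Phi''e^{\beta\Phi'}=e^{\beta x}$, so $\ddb\Phi(x-\beta\tau)$ solves the K\"ahler-Ricci flow on $\cC$. Also
\begin{equation}\label{tip}
\Phi(x)=\Phi(-\infty)+\varrho+O(\varrho^2)\qquad(x\to-\infty).
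\end{equation}
When $D$ is a hyperplane we have $\cC=\C^n\setminus\{0\}$, $x=\log|z|^2$ and $\beta=n$. Then $\Phi$ is smooth and strictly plurisubharmonic across the origin, and the curvature of the soliton tends to $0$ at infinity.

\subsection{From $C^0$ convergence to smooth convergence}
All our higher order estimates come from Y.~Wang's parabolic version \cite{Wang} of Savin's theorem \cite{Savin}. Suppose that $F$ is degenerate elliptic, and is smooth and uniformly elliptic near the Hessians of a smooth solution $\psi$ of $\dot\psi=F(D^2\psi)$. The theorem says that a solution which is sufficiently $C^0$ close to $\psi$ on a backward parabolic cylinder is bounded in $C^{2,\alpha}$ on a smaller cylinder with the same top time. The constants depend only on $\psi$ and on $F$ near those Hessians.

\begin{lem}\label{reg}
Let $\psi_j$ be smooth strictly plurisubharmonic solutions of $\dot\psi_j=\log\det(\p\bar\p\psi_j)+u_j$ on $U\times(\tau_1,\tau_2]$, where $U\subset\C^n$ is open and the $u_j(z)$ are uniformly bounded and pluriharmonic. If $\psi_j$ converges locally uniformly to a smooth strictly plurisubharmonic $\psi$, then it converges in $C^\infty_{loc}$.
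\end{lem}
\begin{proof}
After passing to a subsequence and subtracting $\tau u_j$, we may assume $u_j=0$. The limit is a viscosity solution, hence a classical one. On a compact set, $\psi_j$ also solves the equation with $\log\det$ replaced by $\max(\log\det,-N_j)$ for a large $N_j$. Extended by $-N_j$ outside the positive cone, this operator is continuous and degenerate elliptic. Wang's theorem gives interior $C^{2,\alpha}$ bounds independent of $j$, and the Schauder estimates give the rest.
\end{proof}

\section{Proof of Theorem \ref{T1}}

In this section $\beta=0$, $\phi$ is as in Theorem \ref{T1}, and $\lambda(t)=(a/\ell)^{1+1/n}t^{-1/n}$.

\subsection{Estimates at the scale $x\sim t$}
The first lemma is proved by a scaling argument from pluripotential theory (compare \cite{GLZ}).

\begin{lem}\label{semi}
We have $\ddot\phi\le n/t$.
\end{lem}
\begin{proof}
We may assume $\phi_0>0$. The solution $\phi^r=r\phi(\cdot,t/r)+nt\log r$ has initial value $r\phi_0$ and grows like $rax$. Let $r_1+r_2<2$ and $\e>0$. By concavity of $\log\det$, the function $\frac12(\phi^{r_1}+\phi^{r_2})-\e t$ is a strict subsolution. It lies below $\phi$ at $t=0$ and near $D$, hence everywhere. In the limit we get $\frac12(\phi^{1+r}+\phi^{1-r})\le\phi$. So $0\ge\p_r^2\phi^r|_{r=1}=t^2\ddot\phi-nt$.
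\end{proof}

The solution of \eqref{ode} satisfies
\begin{equation}\label{Hineq}
nH'\le pH''\le C(H'+H'^2)\qquad\text{on }[0,\ell).
\end{equation}
The first inequality holds because $H$ is increasing. For the second, $pH''/H'\to n$ as $p\to0$, while $(H'^2)'=2p^{n-1}(e^H)'$ gives $H'^2\asymp e^H\asymp H''$ near $\ell$.

The function $H_a(p)=H(\ell p/a)+(n+1)\log(\ell/a)$ solves the same differential equation on $[0,a)$. For $x\in\R$ put
$$f_a(x,t)=\sup_{0\le p<a}\big(px-tH_a(p)\big)-t\log t+t .$$
This function is $C^1$, is independent of $x$ for $x\le0$, and equals $ax+o(x)$ at infinity. For $x>0$ the slope $p=f_a'$ is given by $x=tH_a'(p)$, and $f_a''=1/(tH_a'')$. Hence, for $x>0$ and $t\ge1$,
\begin{equation}\label{fa}
\dot f_a=-H_a(p)-\log t=\log(f_a'^{\,n-1}f_a''),\qquad nx\le f_a'/f_a''\le C(x+x^2).
\end{equation}
Expanding $H_a'$ at $p=0$ also gives
\begin{equation}\label{fatip}
f_a(x,t)-f_a(0,t)=(1+o(1))\,\lambda(t)\varrho\qquad\text{as }x/t\to0^+ .
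\end{equation}

\begin{lem}\label{outerCY}
As $t\to\infty$ we have $\sup_{x\le t}|\phi-f_a(x,t)|=o(t)$. If $R(t)=o(t)$, then $\sup_{x\le R(t)}|\dot\phi-n\log\lambda(t)|\to0$.
\end{lem}
\begin{proof}
Fix a small $\e>0$. We claim that for large $N$ and $C$,
\begin{equation}\label{sand}
f_{a-\e}(x+N,t)-\e t-C<\phi<f_{a+\e}(x-N,t)+\e t+C\qquad(t\ge1).
\end{equation}
Given $N$, we choose $C$ so that this holds at $t=1$. It also holds near $D$, locally uniformly in $t$. So we only have to exclude a first contact point in $M$.

For large $N$ we have $A+nNB>e^{-\e}$ on $M$. By \eqref{radial} and \eqref{fa}, the left side of \eqref{sand} is then a strict subsolution. Likewise $A+CB(x+x^2)<e^\e$ on $\{x>N\}$ for large $N$, with $C$ as in \eqref{fa}. So the right side is a strict supersolution there.

Suppose that $\phi$ touches the right side at a point $z$ with $x(z)\le N$. Then $d\phi(z)=0$ and $\phi\le\phi(z)$ on the smoothly bounded set $\{x\le N\}$. So the real Hessian of $\phi$ at $z$ is nonpositive on a half space, and hence nonpositive. This is impossible, and \eqref{sand} follows. Since $t^{-1}f_a(x,t)+\log t$ is a continuous function of $(a,x/t)$, letting $\e\to0$ proves the first assertion.

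Now let $t_j\to\infty$ and $x(z_j)=o(t_j)$. The functions $\tau\mapsto t_j^{-1}\phi(z_j,t_j\tau)+\tau\log t_j$ converge on $[\frac12,2]$ to the smooth function $f_a(0,\tau)$. They are uniformly semiconcave by Lemma \ref{semi}, so their derivatives at $\tau=1$ converge. Thus $\dot\phi(z_j,t_j)+\log t_j\to-H_a(0)$, which is the second assertion.
\end{proof}

\subsection{Passing to smaller scales}

\begin{prop}\label{innerCY}
There are $\e_1,R_0,C>0$ with the following property. Let $\psi$ be smooth and strictly plurisubharmonic on $\{x\le R\}$, with $|\log\MA(\psi)|\le\delta$ and $|\psi-\phi_\TY|\le\delta R^{1+1/n}$ for some $0<\delta\le\e_1$. Then
$$\osc_{x\le r}(\psi-\phi_\TY)\le C\delta\,r^{1+1/n}\qquad\text{for }R_0\le r\le R.$$
\end{prop}
\begin{proof}
Put $w=\psi-\phi_\TY$ and $e(r)=r^{-1-1/n}\osc_{x\le r}w$. We will use only the bound on $\MA(\psi)$ to show that, if $R$ is large and $\e:=e(R)+\delta$ is small, then
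\begin{equation}\label{decayCY}
e(R/4)\le CR^{-1/2}\e+C\delta .
\end{equation}
For large $R$ the right side is at most $\frac12e(R)+C\delta$, so the proposition follows by iteration.

\emph{Step 1: geometry of the end.} With $p=(nx)^{1/n}$, Theorem \ref{TY} gives
$$\omega_\TY=(1+o(1))\Big(p\,\Theta+\frac p{nx}\,i\p x\wedge\bar\p x\Big).$$
Thus, in this metric and on $\{R/4\le x\le R\}$,
\begin{equation}\label{geom}
\Delta\log x=-\frac{1+o(1)}{xp},\qquad\big|\ddb(x/R-\tfrac12)^2\big|\le CR^{-1-1/n}.
\end{equation}
Around a point $(z_1,z')$ of this region we use the chart $\zeta\mapsto(z_1e^{\kappa\sqrt R\zeta_1},z'+\kappa\zeta')$ on the unit ball, where $\kappa$ is small and fixed. It is a local biholomorphism, though not injective. In it $R^{-1/n}\omega_\TY$ is uniformly equivalent to the Euclidean metric, and $x$ varies by at most $\sqrt R$. The level sets of $x$ are circle bundles over $D$. They are connected and have bounded intrinsic diameter for $R^{-1/n}\omega_\TY$.

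\emph{Step 2: $w$ is near its maximum on average.} Let $E=\e R^{1+1/n}$. Let $z_0$ be a minimum point of $\tilde w=w+32E(x/R-\frac12)^2$ on $\{x\le R\}$. Since $\osc w\le E$, the value $r=x(z_0)$ lies in $[0.3R,0.7R]$. Let $w_-=w(z_0)$ and $w_+$ be the minimum and the maximum of $w$ on $\{x=r\}$. Comparing $\psi$ with $e^{\pm\delta/n}\phi_\TY$ gives
\begin{equation}\label{inside}
w_--C\delta R^{1+1/n}\le w\le w_++C\delta R^{1+1/n}\qquad\text{on }\{x\le r\}.
\end{equation}
The arithmetic-geometric mean inequality gives $\Delta w\ge-\delta$. So \eqref{geom} and the maximum principle give $w\le w_++CE\log(x/r)$ on $\{r\le x\le R\}$.

Put $E'=C(ER^{-1/2}+\delta R^{1+1/n})$ with $C$ large. Then $v=w_++E'-w$ is nonnegative on $\{x\le r+\sqrt R\}$, satisfies $\Delta v\le\delta$, and equals $E'$ at a point of $\{x=r\}$. Apply Moser's weak Harnack inequality along a chain of boundedly many charts centred on $\{x=r\}$. In the chart centred at $z_0$ we obtain
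\begin{equation}\label{L1}
\int_{|\zeta|<1/2}v\le CE'.
\end{equation}

\emph{Step 3: $w$ is near its minimum on a set of definite measure.} In the same chart let $W=R^{-1/n}(\tilde w-\tilde w(z_0))+\e|\zeta|^2$. Then $W(0)=0$, and $W\ge\e/4$ on $|\zeta|=\frac12$. Let $\Gamma\subset\{|\zeta|<\frac12\}$ be the set of points at which $W$ has a supporting affine function on this ball with slope at most $\e/4$. All such slopes occur, so $\e^{2n}\le C\int_\Gamma\det D^2W$.

On $\Gamma$ we have $D^2W\ge0$. By \eqref{geom}, the eigenvalues of $\ddb\psi$ relative to $\omega_\TY$ are then at least $1-C\e$. Their product is at most $e^\delta$, so they are also at most $1+C\e$. Hence $\operatorname{tr}D^2W\le C\e$ and $\det D^2W\le C\e^{2n}$ on $\Gamma$. It follows that $|\Gamma|\ge C^{-1}$.

Finally, $W\le\e/8$ on $\Gamma$. So on $\Gamma$ we have $w\le w_-+CER^{-1/2}$, and hence $v\ge w_+-w_--CE'$. Now \eqref{L1} gives $w_+-w_-\le CE'$, and \eqref{inside} gives \eqref{decayCY}.
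\end{proof}

\subsection{Completion of the proof of Theorem \ref{T1}}
Let $\psi_t$ be the rescaling \eqref{rescale} with $\lambda=\lambda(t)$ and $u=-f_a(0,t)/\lambda(t)$. Choose $R(t)\to\infty$ with $R(t)/t\to0$ sufficiently slowly. Since $\lambda R^{1+1/n}\asymp t(R/t)^{1+1/n}$, Lemma \ref{outerCY} and \eqref{fatip} show that $\psi_t(\cdot,0)$ satisfies the hypotheses of Proposition \ref{innerCY} with $R=R(t)$ and $\delta\to0$. So, after adding constants, $\psi_t(\cdot,0)\to\phi_\TY$ locally uniformly.

Lemma \ref{outerCY} also gives $\p_\tau\psi_t\to0$ locally uniformly on $M\times[-1,0]$. Hence $\psi_t\to\phi_\TY$ locally uniformly there, and the convergence is smooth by Lemma \ref{reg}. The curvature bound follows because $\omega_\TY$ is not flat. \qed

\section{Proof of Theorem \ref{T2}}

On a K\"ahler-Einstein Fano manifold, the normalized K\"ahler-Ricci flow converges exponentially fast in every $C^k$ to a K\"ahler-Einstein metric. This is due to Perelman and Tian-Zhu \cite{TZ}; for the exponential convergence see \cite{PSSW,CoS}. We make the following choices in this section and the next.

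\begin{ass}
We have $\beta>0$. The metric $\omega_D$ is the normalized limit of the flow on $D$ from $\eta|_D$, and $h,\Omega$ are chosen as in \S2. The initial potential is
$$\phi_0=ax+\varphi_0-2b\log(x+\varphi_1),$$
where $\varphi_0,\varphi_1\in C^\infty(\oM)$, $\eta=a\Theta+\ddb\varphi_0$ and $x+\varphi_1=-\log\|S\|_{h_0}^2$.
\end{ass}

On compact time intervals the curvature is bounded, so
\begin{equation}\label{rough}
\omega(t)\ge C^{-1}\Theta,\qquad\phi=(a-\beta t)x-2(t+b)\log x+O(1).
\end{equation}
The slope of this expression vanishes at the leading term of $X(t)$, which is where the soliton will form. By the maximum principle the scalar curvature is bounded below on $M\times[0,T)$, that is, $\ddot\phi\le C$. So $\phi$ is bounded above on compact subsets of $M$, uniformly up to time $T$.

\subsection{The Legendre transform}
Let $p$ be a variable dual to $x$, and put $q=a-\beta t-p$. We use $(p,q)$ as independent variables on
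$$\mathcal T=\{p>0,\ 0<q\le q_1,\ p+q\le a\},$$
where $q_1$ will be small. For functions on $\mathcal T$, a prime denotes $\p_p-\p_q$, which is the $p$-derivative at fixed $t$. The $t$-derivative at fixed $p$ is $-\beta\p_q$.

Let $g(z,p,q)$ be smooth on $\oM\times\mathcal T$, with $g''>0$ and $\sigma:=p\Theta-\ddb g>0$. Here $\p,\bar\p$ act on $g$ in the variable $z$. Wherever the equation $g'=x(z)$ has a solution $p=p(z,t)$, we put
$$g^*(z,t)=px-g=\sup_p\,(px-g).$$
With $\theta=\p x-\p g'$, define
$$\cA=\frac{ne^{-x}\,i\theta\wedge\bar\theta\wedge\sigma^{n-1}}\Omega,\qquad\cB=\frac{e^{-x}\sigma^n}\Omega,\qquad\cE[g]=-\beta\p_pg+\log\Big(\frac\cA{g''}+\cB\Big).$$
These are smooth functions on $\oM\times\mathcal T$. On $D$ we have $\cB=0$ and $\cA=(\sigma|_D)^{n-1}/\omega_D^{n-1}$.

\begin{lem}\label{leg}
The function $g^*$ is strictly plurisubharmonic, and $\log\MA(g^*)-\p_tg^*=\cE[g]$ at $p=p(z,t)$. In the metric $\ddb g^*$,
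$$(\p_t-\Delta)p=-\beta-\cE[g]'/g'',\qquad|\p p|^2\le1/g''.$$
\end{lem}
\begin{proof}
Differentiating $g'=x$ gives $g''\p p=\theta$. Hence
$$\ddb g^*=\sigma+g''\,i\p p\wedge\bar\p p,\qquad\p_tg^*=\beta\p_qg.$$
This gives the positivity, the bound on $|\p p|^2$, and $\MA(g^*)=e^{-\beta x}(\cA/g''+\cB)$. The first identity follows since $x=\p_pg-\p_qg$.

Apply this identity to $g-\e p$, for which $\cE[g-\e p]=\cE[g]+\beta\e$, and differentiate at $\e=0$. The derivatives of $(g-\e p)^*$ and of the maximizing point are $p$ and $1/g''$. This gives the formula for $(\p_t-\Delta)p$.
\end{proof}

The initial potential is $\phi_0=\sup_{p<a}(px-g_{\rm in})$, where, with $q=a-p$,
$$g_{\rm in}=2b\log(2b/q)-2b-\varphi_0+q\varphi_1 .$$

\subsection{An approximate solution}
We write $f=\cO(W)$ if
$$|\nabla_z^k(p\p_p)^i(q\p_q)^jf|\le C_{ijk}W\qquad\text{for all }i,j,k\geq0,$$
where $\nabla_z$ is taken in a fixed metric on $\oM$ or $D$. Put
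$$s=2(t+b),\qquad c=s/q^2,\qquad y=cp,\qquad d=p+q^2.$$
Then $s\asymp1$, $s'=0$ and $\p_ps=-2/\beta$. Let $s_0(p)$ be the value of $s$ at $q=0$.

Fix a smooth cutoff $\chi$ which is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Our approximate solution is
\begin{equation}\label{ansatz}
\begin{gathered}
g=-s\log q+\tfrac12(s\log s-s)+m(p\log p-p)+L-V,\\
L=\frac1c\Big(\Lambda(cp)+\frac m\beta\log c\Big),\qquad V=\sum_{j=0}^2q^j\Big(\bar v_j+\chi(p/q^2)(v_j-\bar v_j)\Big).
\end{gathered}
\end{equation}
The first two terms of $g$ describe the cusp, and the next two the soliton. The $\bar v_j$ are constants. The functions $v_j(z,p)$ solve the following equations on $D$, which are forward parabolic as $p$ decreases from $a$. With $\sigma_0=p\Theta+\ddb v_0$,
\begin{equation}\label{vj}
\begin{aligned}
-\beta\p_pv_0&=\log\frac{\sigma_0^{n-1}}{(p\omega_D)^{n-1}},\\
-\beta\p_pv_1&=\Delta_{\sigma_0}v_1,\\
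-\beta\p_pv_2&=\Delta_{\sigma_0}v_2-\frac12|\ddb v_1|^2_{\sigma_0}+\frac{\p_p^2v_0-2\p_pv_1+2v_2}{s_0}+\frac{4m\log p}{\beta s_0^2}.
\end{aligned}
\end{equation}

\begin{lem}\label{vlem}
There are $\delta\in(0,\frac14)$, constants $\bar v_j$ and smooth functions $v_j$ on $\oM\times(0,a]$ which solve \eqref{vj} on $D$ and satisfy, on $\oM$,
$$v_j-\bar v_j=\cO(p^{1+\delta-j/2}),\qquad\sigma_0\asymp p\Theta,\qquad g|_{t=0}=g_{\rm in}+\cO(q^3).$$
\end{lem}
\begin{proof}
At $t=0$ we have $p=a-q$. By \eqref{Lambda}, $g+V-g_{\rm in}$ is then a smooth function of $(z,q)$ near $q=0$, up to $\cO(q^4)$. Its value at $q=0$ is $\varphi_0+\text{const}$. Also
$$V=v_0+q(v_1-\p_pv_0)+q^2(v_2-\p_pv_1+\tfrac12\p_p^2v_0)+\cO(q^3),$$
with the coefficients evaluated at $p=a$. So the condition at $t=0$ prescribes $v_0(\cdot,a)=\varphi_0+\text{const}$, then $v_1(\cdot,a)$, then $v_2(\cdot,a)$.

We first work on $D$. The equation for $v_0$ says that $\sigma_0$ is the K\"ahler-Ricci flow from $\eta|_D$ at time $(a-p)/\beta$. Exponential convergence means that $\sigma_0/p-\omega_D=\cO(p^\delta)$ for a small $\delta>0$. Hence $\p_pv_0=\cO(p^\delta)$ and $v_0=\bar v_0+\cO(p^{1+\delta})$. The limit $\bar v_0$ is constant since $\ddb v_0\to0$.

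Next suppose that $-\beta\p_pv=\Delta_{\sigma_0}v+\cO(p^{r-1})$ with $0<r<1$. In the time $\tau=\log(a/p)$ this reads
$$\p_\tau v=\beta^{-1}\Delta_{\sigma_0/p}v+\cO(e^{-r\tau}).$$
The first nonzero eigenvalue of $-\beta^{-1}\Delta_{\omega_D}$ is at least $1$. So the variance $Y$ of $v$ with respect to $(\sigma_0/p)^{n-1}$ satisfies $\p_\tau Y\le-(2-o(1))Y+Ce^{-r\tau}\sqrt Y$. Hence $\sqrt Y\le Ce^{-r\tau}$. The derivative of the mean of $v$ is then $O(e^{-r\tau})$, and parabolic regularity gives $v=\text{const}+\cO(p^r)$.

Apply this to $v_1$ with $r=\frac12+\delta$. The inhomogeneous term in the equation for $v_2$ is then $\cO(p^{\delta-1})$, which is integrable in $p$. So $v_2=\cO(1)$ by the maximum principle and parabolic regularity. Now apply the same statement to $v_2$ with $r=\delta$.

It remains to extend the $v_j$ to $\oM$. For small $p$ we use the linear extension operator, which gives $\sigma_0\asymp p\Theta$. Near any other value $p_1$, we extend $v_0(\cdot,p_1)$ by Lemma \ref{ext} (by $\varphi_0+\text{const}$ if $p_1=a$), and we extend $v_0(\cdot,p)-v_0(\cdot,p_1)$ linearly. A partition of unity in $p$ preserves positivity. We extend $v_1$ and $v_2$ linearly. Near $p=a$ we correct them by functions vanishing on $D$, so that they take the prescribed values on all of $\oM$.
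\end{proof}

\begin{lem}\label{approx}
For small $q_1$ we have $\sigma=\cO(p)$ and $\sigma\asymp p\Theta$ on $\oM\times\mathcal T$, and
\begin{align}
g'&=s/q+m\log p+\Lambda'(y)+\bar v_1+\cO(d^\delta),\label{g1}\\
g''&=c\,G''(y)\big(1+\cO(q^{2\delta})\big).\label{g2}
\end{align}
On $D\times\mathcal T$ we have $\cE[g]=\cO(q^3d^{\delta-3/2})$.
\end{lem}
\begin{proof}
Where $p\ge2q^2$ we have $V=v_0+qv_1+q^2v_2$. Where $p\le2q^2$, the function $V-\sum\bar v_jq^j$ is $\cO(q^{2+2\delta})$, and it vanishes for $p\le q^2$. So Lemma \ref{vlem} gives the claims on $\sigma$, together with
$$\p_pV=\cO(d^\delta),\qquad V'=-\bar v_1+\cO(d^\delta),\qquad V''=\cO(d^{\delta-1}).$$
Regard $L$ as a function of $(p,c)$. By \eqref{Lambda}, both $cL_c$ and $c^2L_{cc}$ are $\cO(q^2(1+|\log d|))$, and $y\Lambda''(y)=\cO(q^2/d)$. Since $c'=2c/q$ and $c''=6c/q^2$,
\begin{align*}
L'&=\Lambda'(y)+\tfrac2q\,cL_c,\\
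-\beta\p_pL&=-\beta\Lambda'(y)+r_1,& r_1&=\tfrac2s\,cL_c,\\
L''&=c\Lambda''(y)+r_2,& r_2&=\tfrac4q\,y\Lambda''(y)+\tfrac1{q^2}(4c^2L_{cc}+6cL_c)=\cO(d^{-1/2}).
\end{align*}
This gives \eqref{g1}. It also gives $g''=cG''+r_2-V''$, and hence \eqref{g2}.

Put $J=-\beta\p_pg-\log g''+(n-1)\log p$. Using $\log G''+\beta\Lambda'=0$, we find
\begin{equation}\label{J}
J=r_1+\beta\p_pV-\log\Big(1+\frac{r_2-V''}{cG''}\Big).
\end{equation}
On $D$ we have $\cE[g]=J+\log\big(\sigma^{n-1}/(p\omega_D)^{n-1}\big)$. If $p\le2q^2$, every term here is $\cO(q^{2\delta})$, as claimed.

If $p\ge2q^2$, then $L=-\frac m{\beta c}\log p+\cO(q^4/p)$ and $1/(cG'')=q^2/s_0+\cO(q^3+q^4/p)$. Also
\begin{gather*}
r_1=\frac{2mq^2}{\beta s_0^2}\log p+\cO(q^3/p),\qquad r_2=-\frac{2m}{\beta s_0}\log p+\cO(q/p),\\
V''=\p_p^2v_0-2\p_pv_1+2v_2+\cO(qp^{\delta-3/2}),\\
\log\frac{\sigma^{n-1}}{\sigma_0^{n-1}}=q\Delta_{\sigma_0}v_1+q^2\Big(\Delta_{\sigma_0}v_2-\frac12|\ddb v_1|_{\sigma_0}^2\Big)+\cO(q^3p^{\delta-3/2}).
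\end{gather*}
Insert these into $\cE[g]$. The coefficients of $1$, $q$ and $q^2$ vanish by \eqref{vj}, and the remainder is $\cO(q^3p^{\delta-3/2})$.
\end{proof}

From now on put $\cE=\cE[g]$ and $\gamma=2\delta/3$.

\begin{lem}\label{offD}
We have $\cE\ge-C$ on $M\times\mathcal T$. At points where $x\ge b/q$ or $p\le q^4$,
$$|\cE|\le Cq^{2+\gamma}p^{\gamma-1},\qquad|\cE'|\le Cq^{2\delta}(1/p+1/q).$$
\end{lem}
\begin{proof}
We have $\cE=J+\log(p^{1-n}\cA+p^{1-n}g''\cB)$. By \eqref{J} and Lemma \ref{approx}, $J$ and $p^{1-n}\cA$ are $\cO(1)$ on $\oM$. The latter is nonnegative, and it has a positive lower bound on $D$, hence on a fixed neighbourhood of $D$. Also $p^{1-n}g''\cB$ is at least $C^{-1}e^{-x}$ and is of the form $e^{-x}\cO(q^{-2})$. This proves $\cE\ge-C$.

The two other bounds hold on $D$, because $q^3d^{\delta-3/2}\le\min(q^{2+\gamma}p^{\gamma-1},q^{2\delta})$. If $x\ge b/q$, then $\cE$, $p\p_p\cE$ and $q\p_q\cE$ differ from their values at a nearest point of $D$ by $O(q^{-2}e^{-x/2})=O(q^3)$. So the bounds hold in this case.

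If $p\le q^4$, then $g$ does not depend on $z$, and $\cE=\cE|_D+\log(A+pg''B)$ with $pg''=n/\beta+\cO(q^{2\delta})$. The bounds follow, since here $q^{2+\gamma}p^{\gamma-1}\ge1$.
\end{proof}

\subsection{The $C^0$ estimate}
For fixed $t$, formula \eqref{g1} shows that $g'\to+\infty$ as $q\to0$, and $g'\to-\infty$ as $p\to0$. So $g^*$ is defined on a closed set $U\subset M\times[0,T)$ whose relative boundary lies in $\{q=q_1\}$. This set contains $M\times[T-q_1/\beta,T)$.

\begin{prop}\label{C0}
We have $|\phi-g^*|\le Cq^{2+\gamma}$ on $U$, where $q=q(z,t)\le\beta(T-t)$.
\end{prop}
\begin{proof}
Put
$$w=Nq^{2+\gamma}e^{-Kp^\gamma},\qquad k=K\gamma p^{\gamma-1}.$$
We choose $K$ large, then $q_1$ small, and then $N$ large. The constants in the preceding lemmas do not increase when $q_1$ decreases. We have
$$\p_pw=-kw,\qquad w'=-\Big(k+\frac{2+\gamma}q\Big)w,\qquad0<w''\le\Big(2k^2+\frac{18}{q^2}+\frac kp\Big)w .$$
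By \eqref{G} and \eqref{g2}, $g''\ge0.9\max(2b/q^2,\,n/(\beta p))$. Since $n\ge2$, this gives
\begin{equation}\label{Lw}
\frac{w''}{g''}\le\Big(CKq^{2\gamma}k+\frac{10}b+\frac59\beta k\Big)w\le\frac23\beta kw.
\end{equation}
For large $N$, Lemma \ref{offD} gives
\begin{equation}\label{absorb}
|\cE|\le\tfrac16\beta kw\qquad\text{if }x\ge b/q\text{ or }p\le q^4 .
\end{equation}
Finally, \eqref{g1} gives
\begin{equation}\label{far}
g'\ge\frac{3b}{2q}\qquad\text{if }p>q^4 .
\end{equation}

\emph{Step 1: $(g+w)^*$ is a subsolution.} For large $N$ we have $(g+w)'<0$ at $q=q_1$. So $(g+w)^*$ is defined and smooth on all of $M\times[0,T)$. Adding $w$ does not change $\cA$ or $\cB$, so \eqref{Lw} gives
$$\cE[g+w]\ge\cE+\beta kw-w''/g''\ge\cE+\tfrac13\beta kw .$$
We need this to be nonnegative where $x=(g+w)'$. By \eqref{absorb} we may assume that $x<b/q$ and $p>q^4$. Then \eqref{far} gives $|w'|\ge b/(2q)$, and hence $kw\ge\frac b2(q+3/k)^{-1}$. This is as large as we wish when $K$ is large and $q_1$ is small. Since $\cE\ge-C$, the claim follows.

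\emph{Step 2: $g^*+w$ is a supersolution on $U$.} Here $w$ is evaluated at the point $p(z,t)$ given by $g'=x$. By \eqref{far}, the bounds of Lemma \ref{offD} apply on all of $U$. Since $1/g''\le C\min(p,q^2)\le Cq\sqrt p$,
$$\frac{|w'\cE'|}{g''}\le Cq^{2\delta}\big(k+p^{-1/2}+1\big)w\le\tfrac16\beta kw .$$
So Lemma \ref{leg}, \eqref{Lw} and \eqref{absorb} give, in the metric $\ddb g^*$,
$$(\p_t-\Delta)w=\beta kw-\frac{w'\cE'}{g''}-w''|\p p|^2\ge\tfrac16\beta kw\ge\cE .$$
Thus $\p_t(g^*+w)\ge\log\MA(g^*)+\Delta w$. By concavity, this is at least $\log\MA(g^*+w)$ wherever $\ddb(g^*+w)>0$.

\emph{Step 3: comparison.} At $t=0$ we have $g=g_{\rm in}+\cO(q^3)$ and $g''\asymp q^{-2}$. So for large $N$ we have $(g+w)^*\le\phi_0$ on $M$, and $\phi_0\le g^*+Cq^3\le g^*+w$ on $U$. On $\{q=q_1\}$ the functions $x$ and $g^*$ are bounded and $\phi$ is bounded above. So $\phi\le g^*+w$ there for large $N$.

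At infinity we argue as in the uniqueness proof of \cite{CLS}. On a compact time interval both barriers differ from $\phi$ by $O(1+\log x)$. By \eqref{rough}, for a large $C$ and all small $\e>0$, the function $\phi+\e(x+Ct)$ is a strict supersolution and $\phi-\e(x+Ct)$ is a strict subsolution. Compare these with the barriers and let $\e\to0$. We obtain $(g+w)^*\le\phi\le g^*+w$ on $U$. Since $(g+w)^*\ge g^*-w$ by the definition as a supremum, the proof is complete.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{T2}}
Take $x_0=\bar v_1$ in \eqref{scales}, and let $\lambda$ be as in Theorem \ref{T3}. Note that $Q(t)$ is the value of $c$ at $p=0$.

Evaluate \eqref{ansatz} at the time $t+\tau/Q$ and at $p=\xi/Q$, so that $q=\beta(T-t)-(\xi+\beta\tau)/Q$. Taylor's formula gives
$$Qg=C(t)+X\xi-n\tau\log\lambda+G(\xi)+\beta\tau\xi+\tfrac12\beta^2\tau^2+o(1)$$
as $t\to T$, uniformly for $z\in\oM$ and for bounded $\xi>0$ and $\tau$. By convexity we may pass to Legendre transforms. Also $Q|\phi-g^*|\le C(T-t)^\gamma$ by Proposition \ref{C0}. Hence, uniformly for $\tau$ bounded and $x-X$ bounded above,
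\begin{equation}\label{front}
Q\,\phi(\cdot,t+\tau/Q)+C(t)-n\tau\log\lambda=\Phi(x-X-\beta\tau)-\tfrac12\beta^2\tau^2+o(1).
\end{equation}
The left side solves \eqref{pma} with $\mu$ replaced by $e^{-\beta X}\mu$. Lemma \ref{reg}, applied in the coordinates $(e^{X/2}z_1,z')$, now proves the first assertion of the theorem.

If $D$ is a hyperplane, choose linear coordinates on $\C^n$ with $e^x/|z|^2\to1$ at infinity. For $z=e^{X/2}\zeta$ we have $e^{x-X}\to|\zeta|^2$ locally uniformly on $\C^n$. So \eqref{front} and Lemma \ref{reg} apply across the origin. The next lemma then shows that $Q^{-1}\sup_M|\Rm|$ tends to the maximal curvature of Cao's soliton, which completes the proof. The lemma holds for every $D$.

\begin{lem}\label{neck}
If $t_j\to T$ and $x(z_j)-X(t_j)\to+\infty$, then $|\Rm|(z_j,t_j)=o(Q(t_j))$.
\end{lem}
\begin{proof}
Let $p_j,q_j,s_j,c_j,y_j$ be the values determined by $g'=x$ at $(z_j,t_j)$. Then $p_j,q_j\to0$. By \eqref{g1} we have $y_j\ge Q(t_j)p_j\to\infty$ and $x(z_j)=s_j/q_j+m\log p_j+O(1)$. It suffices to show that $p_j|\Rm|(z_j,t_j)$ is bounded.

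We may assume that $z_j$ converges to a point of $D$. Near it write $x=-\log|z_1|^2+F(z_1,z')$, so that $\ddb F(0,z')=\omega_D$. Substitute
$$z_1=z_1(z_j)e^{\sqrt{y_j}\,\zeta},\qquad t=t_j+p_j\tau,\qquad q=q_j-\xi p_j/\sqrt{y_j},$$
with $|\zeta|<1$, $-1<\tau\le0$ and $\xi$ bounded. Then $p/p_j=1-\beta\tau+\xi/\sqrt{y_j}$ and $q/q_j=1+O(\sqrt{p_j})$. Also $z_1\to0$, because $\sqrt{y_j}=o(x(z_j))$. In this region $L$ and $V$ vary by $o(p_j)$. So \eqref{ansatz} gives
\begin{multline*}
p_j^{-1}(px-g)=C_j-\tau\log c_j+(1-\beta\tau)\big(x+m-m\log(p_j(1-\beta\tau))\big)\\
-2\xi\re\zeta-\tfrac12\xi^2+o(1).
\end{multline*}
Maximize over $\xi$, and use that $|\phi-g^*|\le Cq^{2+\gamma}=o(p_j)$. After subtracting a term which is pluriharmonic in space and affine in $\tau$, we find that $p_j^{-1}\phi$ converges uniformly to
$$2(\re\zeta)^2+(1-\beta\tau)\big(F(0,z')+m-m\log(1-\beta\tau)\big).$$
The $\tau$-derivative of the subtracted term is $-\beta x-\log c_j+(n-1)\log p_j+O(1)$. The density of $\mu$ in the coordinates $(\zeta,z')$ is $\asymp c_jp_je^{\beta x}$. So the functions $u_j$ in Lemma \ref{reg} are bounded. Hence $p_j^{-1}\omega(t_j)$ converges smoothly in this chart, to the product of a flat metric and $\omega_D$.
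\end{proof}

\section{Proof of Theorem \ref{T3}}

The error in Proposition \ref{C0} is a power of $T-t$, while $\lambda(t)$ is exponentially small. The next proposition bridges this gap. Put $P(R)=\{\varrho\le R\}\times[-R,0]\subset M\times\R$.

\begin{prop}\label{innerAC}
There are $\e_1,R_0,C>0$ with the following property. Let $\psi$ be a solution on $P(R)$ with $|\psi-\phi_\TY|\le\e R$, where $0<\e\le\e_1$. Then for each $r\in[R_0,R]$ there is a pluriharmonic function $u$ on $M$ with $|\psi-\phi_\TY-u|\le C\e r$ on $P(r)$.
\end{prop}

\subsection{A family of approximate solutions}
We use the following facts about a Ricci-flat K\"ahler cone (see \cite[\S3]{CH} and \cite[Theorem 2.14]{HS}). Homogeneous harmonic functions of degree in $[0,2)$ are pluriharmonic. One of degree $2$ is the sum of a pluriharmonic function and a Reeb invariant harmonic function, and the gradient of the latter is a holomorphic vector field. On $\cC$ the invariant ones are the functions $\varrho\alpha$ with $\alpha\in\ker(\Delta_{\omega_D}+\beta)$.

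Let $\mathcal H=\R\oplus\ker(\Delta_{\omega_D}+\beta)\subset C^\infty(D)$, and write $\bar\alpha$ for the constant component of $\alpha\in\mathcal H$. The gradient of $\varrho(\alpha-\bar\alpha)$ is holomorphic, divergence free and $\C^*$-invariant. Pull back $\varrho$ by its flow, for a fixed normalizing time, and multiply by $e^{\bar\alpha}$. This gives a function $\varrho e^{f_\alpha}$ on $\cC$ with $(\ddb(\varrho e^{f_\alpha}))^n=e^{n\bar\alpha}(\ddb\varrho)^n$. Here $f_\alpha=\alpha+O(|\alpha|^2)\in C^\infty(D)$ depends smoothly on $\alpha$.

Extend $f_\alpha$ to $\oM$ by the linear extension operator, and put
$$\Psi_\alpha=\phi_\TY+\varrho(e^{f_\alpha}-1)+n\bar\alpha\tau .$$
Decrease $\nu$ in Theorem \ref{TY} so that $\nu<1$ and $e^{-x/2}\le C\varrho^{-\nu}$. For small $\alpha$ we have $\ddb\Psi_\alpha\asymp\ddb\varrho$, and
\begin{equation}\label{Psierr}
|\dot\Psi_\alpha-\log\MA(\Psi_\alpha)|\le C|\alpha|\varrho^{-\nu}.
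\end{equation}
Indeed, by Theorem \ref{TY}, $\log\MA(\Psi_\alpha)$ differs from $\log(\MA(\varrho e^{f_\alpha})/\MA(\varrho))$ by $O(|\alpha|\varrho^{-\nu})$. The latter function minus $n\bar\alpha$ is smooth in $(z,\alpha)$ for $z\in\oM$, as in \eqref{radial}. It vanishes on $D$ and at $\alpha=0$, so it is $O(|\alpha|e^{-x/2})$.

\begin{lem}\label{linear}
There are $C_0,\nu_0>0$ with the following property. Let $v$ solve the heat equation of $\cC$ on $\{\varrho<1\}\times(-1,0]$, with $|v|\le1$. Then
$$|v-u-\varrho\alpha-n\bar\alpha\tau|\le C_0(\varrho+|\tau|)^{1+\nu_0}\qquad\text{for }\varrho,|\tau|\le\tfrac12,$$
where $\alpha\in\mathcal H$, $|\alpha|\le C_0$, and $u$ is the real part of a finite sum of homogeneous holomorphic functions of nonnegative degree.
\end{lem}
\begin{proof}
The vertex is removable for bounded solutions. Cut off $v$ and apply Duhamel's formula with the Bessel series for the heat kernel of the cone \cite{Cheeger}. This expands $v$ at the vertex into parabolically homogeneous solutions, with bounded coefficients and remainder. Their degrees are $\kappa+2l$, where $l\geq0$ is an integer and $\kappa\ge0$ is the degree of a homogeneous harmonic function. These degrees form a discrete set.

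The terms of degree at most $2$ are harmonic functions and a multiple of $\varrho+n\tau$. Now use the facts above. Note that a homogeneous pluriharmonic function of positive degree is the real part of a multiple of its derivative along the holomorphic Euler field.
\end{proof}

\subsection{Passing to smaller scales}

\begin{lem}\label{improve}
There are $\vartheta,\e_0\in(0,1)$ with the following property. Let $\psi$ be a solution with $|\psi-\Psi_\alpha|\le\e R$ on $P(R)$, and suppose that
$$\e+|\alpha|+R^{-1}+|\alpha|R^{-\nu}/\e\le\e_0 .$$
Then there are $\alpha'\in\mathcal H$ and a pluriharmonic function $u$ on $M$ such that $|\alpha'-\alpha|\le C_0\e$ and $|\psi-\Psi_{\alpha'}-u|\le\frac12\e\vartheta R$ on $P(\vartheta R)$.
\end{lem}
\begin{proof}
Fix $\vartheta\le\frac14$ with $C_0(2\vartheta)^{1+\nu_0}\le\vartheta/8$. Suppose that there are counterexamples $\psi_j,\alpha_j,\e_j,R_j$ with $\e_0\to0$. Put $v_j=(\psi_j-\Psi_{\alpha_j})/(\e_jR_j)$, so that $|v_j|\le1$.

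\emph{Step 1: away from the vertex.} Pull back by $\iota_X$ with $e^{\beta X/n}=R_j$, and divide $\tau$ by $R_j$. By Lemma \ref{reg}, $\psi_j/R_j\to\varrho$ smoothly on compact subsets of $\{\varrho<1\}\times(-1,0]\subset\cC\times\R$. So $v_j$ solves a linear parabolic equation whose coefficients tend to those of the heat equation. Its right side tends to $0$ by \eqref{Psierr}. Hence a subsequence of $v_j$ converges locally uniformly to a solution $v$ of the heat equation. Let $u,\alpha$ be given by Lemma \ref{linear}.

The homogeneous holomorphic functions which make up $u$ are sections of $\cO_D^{\otimes l}|_D$ with $l\ge0$. By Kodaira vanishing they extend to sections $S_l$ on $\oM$. The functions
$$u_j=\re\sum_lR_j^{-nl/(2\beta)}S_l/S^l$$
are pluriharmonic on $M$, and their pullbacks converge to $u$. The $l$-th term is bounded by $C(\varrho/R_j)^{nl/(2\beta)}$. Put $\alpha_j'=\alpha_j+\e_j\alpha$ and
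$$\tilde v_j=\frac{\psi_j-\Psi_{\alpha_j'}}{\e_jR_j}-u_j .$$
The pullbacks of $\tilde v_j$ converge to $v-u-\varrho\alpha-n\bar\alpha\tau$. So for every $\kappa>0$ and all large $j$,
\begin{equation}\label{annulus}
|\tilde v_j|\le\vartheta/4\qquad\text{where }\varrho\ge\kappa R_j\text{ and }\varrho+|\tau|\le2\vartheta R_j .
\end{equation}

\emph{Step 2: no concentration at the vertex.} Let $\kappa$ be small, let $\tau_0\in[-\vartheta R_j,0]$, and put $I=[\tau_0-\kappa^{\nu/2}R_j,\tau_0]$ and $\Sigma=\{\varrho=\kappa R_j\}\times I$. We claim that for large $j$,
\begin{equation}\label{nonconc}
\min_\Sigma v_j-\kappa^{1-\nu}\le v_j(\cdot,\tau_0)\le\max_\Sigma v_j+\kappa^{1-\nu}\qquad\text{on }\{\varrho\le\kappa R_j\}.
\end{equation}
Consider the minimum on $\{\varrho\le\kappa R_j\}\times I$ of
$$v_j-(\varrho/R_j)^{1-\nu}+3\kappa^{-\nu/2}(\tau_0-\tau)/R_j .$$
Since $|v_j|\le1$, it is not attained at the initial time of $I$. Suppose that it is attained off $\Sigma$. Because $\log\varrho$ is plurisubharmonic, $\ddb\varrho^{1-\nu}\ge(1-\nu)^2\varrho^{-\nu}\ddb\varrho$. So at the minimum point
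$$\ddb\psi_j\ge(1+Z)\,\ddb\Psi_{\alpha_j},\qquad Z=C^{-1}\e_j(R_j/\varrho)^\nu .$$
Our hypotheses give $|\alpha_j|\varrho^{-\nu}=o(\min(1,Z))$. Hence, by \eqref{Psierr}, for large $j$,
\begin{align*}
3\e_j\kappa^{-\nu/2}\ge\dot\psi_j-\dot\Psi_{\alpha_j}&\ge n\log(1+Z)-C|\alpha_j|\varrho^{-\nu}\\
&\ge\min(1,Z)\ge C^{-1}\e_j\kappa^{-\nu}.
\end{align*}
This is false for small $\kappa$, which proves the lower bound in \eqref{nonconc}. For the upper bound, reverse the signs of the two added terms and consider the maximum. There $0<\ddb\psi_j\le(1-Z)\ddb\Psi_{\alpha_j}$, and $\log(1-Z)\le-Z$ gives the same contradiction.

The oscillation of $v_j-\tilde v_j$ on $\{\varrho\le\kappa R_j\}\times I$ tends to $0$ with $\kappa$, uniformly in $j$ and $\tau_0$. So for small $\kappa$ and large $j$, \eqref{annulus} and \eqref{nonconc} give $|\tilde v_j|\le\vartheta/2$ on all of $P(\vartheta R_j)$. This contradicts the choice of $\psi_j$.
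\end{proof}

\begin{proof}[Proof of Proposition \ref{innerAC}]
Put $r_i=\vartheta^iR$ and $\delta_i=\e\max(2^{-i},r_i^{-\nu/2})$, for those $i\geq0$ with $r_i\ge R_0$. For large $R_0$ we have $\sum\delta_i\le3\e$. We construct $\alpha_i$ and pluriharmonic $u_i$ with
$$|\psi-\Psi_{\alpha_i}-u_i|\le\delta_ir_i\ \text{ on }P(r_i),\qquad|\alpha_i|\le C_0\sum_{l<i}\delta_l\le3C_0\e,$$
starting from $\alpha_0=0$ and $u_0=0$. At each stage $|\alpha_i|r_i^{-\nu}/\delta_i\le3C_0R_0^{-\nu/2}$. So Lemma \ref{improve} applies to $\psi-u_i$ if $R_0$ is large and $\e_1$ is small. Since $\delta_{i+1}\ge\delta_i/2$, the induction continues. The proposition follows because $|\Psi_{\alpha_i}-\phi_\TY|\le C|\alpha_i|r_i$ on $P(r_i)$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{T3}}
Let $\psi_t$ be the rescaling \eqref{rescale} with $\lambda=\lambda(t)$, and put $\bar R=e^{\beta X/n}=(Q\lambda)^{-1}$. Up to a constant, $\bar R^{-1}\psi_t(\cdot,\bar R\tau)$ is the left side of \eqref{front}. By \eqref{tip}, after adjusting the constant,
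$$|\psi_t-\varrho|\le(C\kappa^2+o(1))\bar R\qquad\text{on }P(\kappa\bar R),\quad0<\kappa\le1 .$$
Let $\kappa=\kappa(t)\to0$ sufficiently slowly, and put $R=\kappa\bar R\to\infty$. Then $|\psi_t-\phi_\TY|=o(R)$ on $P(R)$. Proposition \ref{innerAC} with fixed $r$, followed by Lemma \ref{reg}, gives $\lambda^{-1}\omega(t)\to\omega_\TY$ in $C^\infty_{loc}(M)$.

For the curvature it remains to show that $\lambda(t_j)|\Rm|(z_j,t_j)\to0$ whenever $t_j\to T$ and $x(z_j)\to\infty$. If $x(z_j)-X(t_j)$ is bounded below, then $|\Rm|=O(Q)=o(1/\lambda)$ by Theorem \ref{T2} and Lemma \ref{neck}.

If instead $x(z_j)-X(t_j)\to-\infty$, we may choose $\kappa$ so that $r_j=2\varrho(z_j)\le R$. Apply Proposition \ref{innerAC} with $r=r_j$, and then Lemma \ref{reg}. It follows that $(\lambda r_j)^{-1}\omega(t_j)$ converges smoothly near $z_j$ to the cone metric. So $\lambda|\Rm|(z_j,t_j)=O(1/r_j)\to0$.

Finally, suppose that $\omega_\TY$ is flat. Having Euclidean volume growth, it is Euclidean, and so is its asymptotic cone. Then $D=\PP^{n-1}$ with normal bundle $\cO(1)$, and hence $\beta=n$. By the Kobayashi-Ochiai theorem \cite{KO}, $\oM=\PP^n$ and $D$ is a hyperplane. \qed

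\begin{rem}
Applied to static solutions, Propositions \ref{innerCY} and \ref{innerAC} give a uniqueness statement with no hypothesis on the metric. If $\psi$ is smooth and strictly plurisubharmonic on $M$, $\MA(\psi)=1$ and $\psi/\varrho\to1$ at $D$, then $\ddb\psi=\omega_\TY$.
\end{rem}

\begin{thebibliography}{99}
\bibitem{App} A. Appleton, \emph{Eguchi-Hanson singularities in $U(2)$-invariant Ricci flow}, Peking Math. J. 6 (2023).
\bibitem{BK} S. Bando and R. Kobayashi, \emph{Ricci-flat K\"ahler metrics on affine algebraic manifolds. II}, Math. Ann. 287 (1990).
\bibitem{BG1} O. Biquard and H. Guenancia, \emph{Degenerating K\"ahler-Einstein cones, locally symmetric cusps, and the Tian-Yau metric}, Invent. Math. 230 (2022).
\bibitem{BG2} O. Biquard and H. Guenancia, \emph{Degenerating conic K\"ahler-Einstein metrics to the normal cone}, preprint (2024).
\bibitem{Bl} Z. B{\l}ocki, \emph{On uniform estimate in Calabi-Yau theorem}, Sci. China Ser. A 48 (2005).
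\bibitem{Cao1} H.-D. Cao, \emph{Deformation of K\"ahler metrics to K\"ahler-Einstein metrics on compact K\"ahler manifolds}, Invent. Math. 81 (1985).
\bibitem{Cao2} H.-D. Cao, \emph{Existence of gradient K\"ahler-Ricci solitons}, in Elliptic and parabolic methods in geometry, A K Peters, 1996.
\bibitem{Chau} A. Chau, \emph{Convergence of the K\"ahler-Ricci flow on noncompact K\"ahler manifolds}, J. Differential Geom. 66 (2004).
\bibitem{CLS} A. Chau, K.-F. Li and L. Shen, \emph{K\"ahler-Ricci flow of cusp singularities on quasi projective varieties}, Adv. Math. 339 (2018).
\bibitem{CT} A. Chau and L.-F. Tam, \emph{On a modified parabolic complex Monge-Amp\`ere equation with applications}, Math. Z. 269 (2011).
\bibitem{Cheeger} J. Cheeger, \emph{Spectral geometry of singular Riemannian spaces}, J. Differential Geom. 18 (1983).
\bibitem{ChS} S.-K. Chiu and G. Sz\'ekelyhidi, \emph{Higher regularity for singular K\"ahler metrics}, Duke Math. J. 172 (2023).
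\bibitem{CCHZ} C. Cifarelli, R. Conlon, M. Hallgren and J. Zhang, \emph{Finite time singularities of the Ricci flow on compact K\"ahler surfaces are of Type I}, arXiv:2609.16733.
\bibitem{CoS} T. Collins and G. Sz\'ekelyhidi, \emph{The twisted K\"ahler-Ricci flow}, J. Reine Angew. Math. 716 (2016).
\bibitem{CH} R. Conlon and H.-J. Hein, \emph{Asymptotically conical Calabi-Yau manifolds, I}, Duke Math. J. 162 (2013).
\bibitem{DP} P. Daskalopoulos and M. del Pino, \emph{Type II collapsing of maximal solutions to the Ricci flow in $\R^2$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 24 (2007).
\bibitem{DH} P. Daskalopoulos and R. Hamilton, \emph{Geometric estimates for the logarithmic fast diffusion equation}, Comm. Anal. Geom. 12 (2004).
\bibitem{DS} P. Daskalopoulos and N. Sesum, \emph{Type II extinction profile of maximal solutions to the Ricci flow in $\R^2$}, J. Geom. Anal. 20 (2010).
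\bibitem{GLZ} V. Guedj, C. H. Lu and A. Zeriahi, \emph{Pluripotential K\"ahler-Ricci flows}, Geom. Topol. 24 (2020).
\bibitem{Hein} H.-J. Hein, \emph{Gravitational instantons from rational elliptic surfaces}, J. Amer. Math. Soc. 25 (2012).
\bibitem{HS} H.-J. Hein and S. Sun, \emph{Calabi-Yau manifolds with isolated conical singularities}, Publ. Math. Inst. Hautes \'Etudes Sci. 126 (2017).
\bibitem{HSVZ} H.-J. Hein, S. Sun, J. Viaclovsky and R. Zhang, \emph{Nilpotent structures and collapsing Ricci-flat metrics on the K3 surface}, J. Amer. Math. Soc. 35 (2022).
\bibitem{JS} W. Jian and J. Song, \emph{Type I estimates for the K\"ahler-Ricci flow I, II}, preprints; part II is arXiv:2610.22941.
\bibitem{King} J. R. King, \emph{Self-similar behaviour for the equation of fast nonlinear diffusion}, Philos. Trans. Roy. Soc. London Ser. A 343 (1993).
\bibitem{KO} S. Kobayashi and T. Ochiai, \emph{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. 13 (1973).
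\bibitem{LT} G. La Nave and G. Tian, \emph{Soliton-type metrics and K\"ahler-Ricci flow on symplectic quotients}, J. Reine Angew. Math. 711 (2016).
\bibitem{LLV} M. Li, H. Liu and J. Viaclovsky, \emph{Cusp formation and Tian-Yau bubbles for Cheng-Yau metrics}, arXiv:2612.16761.
\bibitem{LZ} J. Lott and Z. Zhang, \emph{Ricci flow on quasi-projective manifolds}, Duke Math. J. 156 (2011).
\bibitem{PSSW} D. H. Phong, J. Song, J. Sturm and B. Weinkove, \emph{The K\"ahler-Ricci flow and the $\bar\partial$ operator on vector fields}, J. Differential Geom. 81 (2009).
\bibitem{Savin} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).
\bibitem{TY1} G. Tian and S.-T. Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature. I}, J. Amer. Math. Soc. 3 (1990).
\bibitem{TY2} G. Tian and S.-T. Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature. II}, Invent. Math. 106 (1991).
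\bibitem{TZ} G. Tian and X. Zhu, \emph{Convergence of K\"ahler-Ricci flow}, J. Amer. Math. Soc. 20 (2007).
\bibitem{Wang} Y. Wang, \emph{Small perturbation solutions for parabolic equations}, Indiana Univ. Math. J. 62 (2013).
\bibitem{XZ} T. Xu and Z. Zhang, \emph{Collapsed finite time singularities of the K\"ahler-Ricci flow on complex surfaces are of Type I}, arXiv:2609.18834.
\end{thebibliography}

\end{document}
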